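# Anderson localization for quantum percolation

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the adjacency operator of Bernoulli site or bond percolation on $\mathbb Z^d$ has pure point spectrum and strong dynamical localization near its spectral edges, for every $d\ge2$ and every $p\in(0,1)$. In particular, this holds on the infinite cluster. The proof uses neither a Wegner estimate nor unique continuation, both of which fail for this model. It also gives edge localization for every nonconstant i.i.d. potential bounded below, on every connected periodic graph.

## 1. Introduction

### Previous results

Quantum percolation, introduced by de Gennes, Lafore and Millot [GLM], is the study of the adjacency operator $A_\omega$ of the open subgraph of Bernoulli percolation on $\mathbb Z^d$. For $p<p_c$ all clusters are finite and localization is trivial. For $p>p_c$ the infinite cluster contains arbitrarily large open cubes, so its spectrum is $[-2d,2d]$. The problem is to prove Anderson localization on this cluster in some energy interval.

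The infinite cluster carries finitely supported eigenfunctions at a dense set of energies, and the integrated density of states jumps at these energies [CCFST, V]. Lifshitz tails are known [KM], as are Wegner estimates after a regular random potential is added [V]. These results do not exclude continuous spectrum for $A_\omega$ in any interval. The absence of a localization proof is noted in [AV], and to my knowledge none has appeared since. On regular trees, Becker and Oltman [BO] recently excluded absolutely continuous spectrum for $p$ slightly above $p_c$, without obtaining pure point spectrum.

The closest localization theorems concern singular potentials with fixed hopping. Following the continuum work of Bourgain and Kenig [BK], edge localization for the Anderson–Bernoulli model was proved on $\mathbb Z^2$ by Ding and Smart [DS], on $\mathbb Z^3$ by Li and Zhang [LZ], and on every $\mathbb Z^d$ by Li, Liu and Zhang [LLZ]. The last result extends to all nondegenerate compactly supported laws. Imbrie [I] proved localization at weak hopping for potentials taking sufficiently many equally spaced values.

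All of these proofs need lower bounds on eigenfunctions, that is, some form of unique continuation. Finitely supported eigenfunctions rule this out on percolation clusters. They also rule it out on periodic graphs such as the kagome lattice, as Imbrie points out.

### Results

For a self-adjoint operator $H$ and an open set $I\subset\mathbb R$, define
$$\mathcal C_H(x,y;I)=\sup\{|\langle\delta_x,f(H)\delta_y\rangle|:f\in C_c(I),\ |f|\le1\}.$$
This is the total variation on $I$ of a spectral measure, so it also controls Borel functions with $|f|\le 1_I$. We set it to zero if $x$ or $y$ is a deleted site. A random operator is **localized in $I$** if there is $c>0$ such that, for every $s>0$ and all $x,y$,
$$\mathbb P\big(\mathcal C_H(x,y;I)>e^{-c|x-y|}\big)\le C_s(1+|x-y|)^{-s}.\tag{1}$$

Since $\mathcal C_H\le1$, (1) implies strong dynamical localization:
$$\mathbb E\sup_{\tau\in\mathbb R}\sum_y|x-y|^s\,|\langle\delta_y,e^{-i\tau H}1_I(H)\delta_x\rangle|^2<\infty\qquad\text{for all }s>0.$$
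By the RAGE theorem, the spectrum in $I$ is almost surely pure point. By Borel–Cantelli, almost surely all the vectors $1_{\{E\}}(H)\delta_x$ with $E\in I$ decay exponentially. Gram–Schmidt then gives an orthonormal basis of $\operatorname{Ran}1_I(H)$ consisting of exponentially decaying eigenfunctions.

**Theorem 1.** *Let $d\ge2$ and $0<p<1$. There is $\eta>0$ such that the adjacency operators of site and bond percolation on $\mathbb Z^d$ are localized in $\{|E|>2d-\eta\}$. The graph Laplacian of bond percolation is localized in $(4d-\eta,\infty)$.*

This follows from a more general result. Let $\mathbb X$ be the product of $\mathbb Z^d$ with a finite set, with distances measured in $\mathbb Z^d$. We take the following data.

- $T$ is a symmetric, $\mathbb Z^d$-periodic, finite-range matrix on $\mathbb X$, with nonnegative entries and connected graph.
- $T_\xi$ is a real symmetric random matrix with $|T_\xi(x,y)|\le T(x,y)$. Its $(x,y)$ entry is a function of $(\xi_x,\xi_y)$, where the $\xi_x$ are i.i.d.
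- The $V_x\in[0,\infty]$ are i.i.d., independent of $\xi$, and not almost surely constant. Sites with $V_x=\infty$ are deleted.

**Theorem 2.** *The nonnegative operator $H=\|T\|-T_\xi+V$ on $\ell^2(\{V<\infty\})$ is localized in $(-\eta,\eta)$ for some $\eta>0$.*

If $T_\xi=T$ and $0$ is in the support of the law of $V_x$, then $0$ is the bottom of the spectrum. Theorem 2 thus covers site percolation and the Anderson–Bernoulli model on every connected periodic graph, including the kagome lattice. It needs no moment assumption on $V$.

We make no claim about energies away from the edges, or about which eigenfunctions are finitely supported.

### Method

The key idea of [I] is to take a Schur complement around a resonant region and find the most influential site on its boundary. The randomness at that site acts as a rank-one perturbation and, with positive probability, lowers the number of resonant eigenvalues. Unique continuation is needed there to show that some site has enough influence.

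We apply this idea to a different integer: the number of non-small eigenvalues of the *boundary response* of the region. A state invisible from the boundary is not counted, and need not be moved. A counted eigenvector is a unit vector on the boundary, so it automatically has an influential site. Once the count is zero, the region acts on its exterior almost exactly like a nonresonant one (Sections 3–4).

Invisible states may still amplify an eigenfunction by an arbitrarily large factor. Section 5 shows that this factor is cancelled by extra decay near the eigenfunction's center.

We also use the multiscale geometry of Fröhlich and Spencer [FS], free sites as in [BK], the Combes–Thomas argument [CT], and the comparison of independent regions of von Dreifus and Klein [DK].

## 2. A finite-volume criterion

Let $X$ be a finite set of *sites*, partitioned into possibly empty *cells* indexed by $\mathbb Z^d$. In this setting $|x-y|$ is the $\ell^\infty$ distance between cells, and $\Lambda_r(z)$ is the ball of radius $r$. Cells at distance one are adjacent. A set of cells also denotes the set of its sites. Some deterministic sites are called *wall sites*.

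The randomness consists of mutually independent variables: one variable $\xi_z$ for each cell, and one real variable $V_x$ for each wall site. Let $H=h+V$, with $h$ real symmetric and $V$ diagonal. The entry $h(x,y)$ is a function of the $\xi$-variables of the cells of $x$ and $y$. The variable $\xi_z$ determines $V$ at the non-wall sites of $z$. It also determines whether $z$ belongs to a set $D$ of nonempty cells, called *defects*.

For a number $\Theta\ge2$, assume the following.

- **(A1)** Cells have at most $\Theta$ sites, and $\sum_y|h(x,y)|\le\Theta$. For $x,y$ in different cells, $h(x,y)=0$ unless both are wall sites and $|x-y|=1$.
- **(A2)** At each wall site, $\mathbb P(|V_x|\le\Theta)\ge1/\Theta$, and $\mathbb P(|V_x-v|\ge1/\Theta)\ge1/\Theta$ for all $v\in\mathbb R$.
- **(A3)** Almost surely, $H+\Theta1_D\ge2/\Theta$.
- **(A4)** $\mathbb P(z\in D)\le\Theta^{-\gamma}$ for every $z$.
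- **(A5)** For each fixed $t\in\mathbb R$, all principal submatrices of $H-t$ are almost surely invertible.

**Theorem 3.** *There is $\gamma=\gamma(d)$ such that (A1)–(A5) imply (1) for $I=(-\Theta^{-9},\Theta^{-9})$, with $c=c(d,\Theta)$ and $C_s=C_s(d,\Theta)$.*

### Proof of Theorem 2 from Theorem 3

Choose $0\le v_1<v_2<\infty$ and $q_0>0$ such that $\mathbb P(V_x\le v_1)\ge q_0$ and $\mathbb P(V_x\ge v_2)\ge q_0$. Let $R_0$ be the range of $T$. The cells are the sets of sites over the cubes of a grid of large side $b$. Wall sites are those within lattice distance $R_0$ of another cell. A cell is a defect if none of its non-wall sites has $V_x\ge v_2$. Thus
$$\mathbb P(z\in D)\le(1-q_0)^{(b-2R_0)^d}.\tag{2}$$

Define $H^\varepsilon$ by replacing $V_x$ with $\min(V_x,1/\varepsilon)+\varepsilon\theta_x$, where the $\theta_x$ are independent and uniform on $[0,1]$, and restricting to a finite union of cells. Let this union increase to $\mathbb X$ as $\varepsilon\to0$. Put $h=\|T\|-T_\xi$, and collect all variables of a cell, other than its wall potentials, into one cell variable. The $\theta_x$ ensure (A5).

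Perron–Frobenius on the finite quotient gives a positive periodic $\psi$ with $T\psi=\lambda\psi$. The Schur test and truncation of $\psi$ to large cubes show that $\lambda=\|T\|$. For finitely supported $f$,
$$\langle f,hf\rangle\ge\langle|f|,(\lambda-T)|f|\rangle=\frac12\sum_{x,y}T(x,y)\psi(x)\psi(y)\Big(\frac{|f(x)|}{\psi(x)}-\frac{|f(y)|}{\psi(y)}\Big)^2.$$
Join each site of a non-defect cell to a site of that cell with $V\ge v_2$, by a path of length $O(b)$ in the graph of $T$. Each edge or endpoint is used by $O(b^d)$ paths. Cauchy–Schwarz along the paths gives, for small $\varepsilon$,
$$\sum_{x\notin D}|f(x)|^2\le C'b^{d+1}\langle f,H^\varepsilon f\rangle,$$
with $C'$ independent of $b$ and $\varepsilon$. Hence (A3) holds with $\Theta=2C'b^{d+1}$. For a sufficiently large fixed $b$, (A1), (A2) and, by (2), (A4) hold for all small $\varepsilon$. So $H^\varepsilon$ satisfies (1) uniformly in $\varepsilon$.

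It remains to pass to the limit. Let $\zeta\notin\mathbb R$. For a deleted site $y$ we have $(H^\varepsilon-\zeta)\delta_y=\varepsilon^{-1}\delta_y+O(1)$, so $(H^\varepsilon-\zeta)^{-1}\delta_y\to0$. It follows that $(H^\varepsilon-\zeta)^{-1}(H-\zeta)g\to g$ for every $g$ finitely supported on undeleted sites. Such $g$ form a core, so the resolvents converge strongly to $(H-\zeta)^{-1}\oplus0$.

Therefore $f(H^\varepsilon)\to f(H)\oplus0$ strongly for $f\in C_c(\mathbb R)$, and $\mathcal C_H\le\liminf\mathcal C_{H^\varepsilon}$. Fatou's lemma gives (1), since cell distance and lattice distance are comparable at large distances. ∎

### Proof of Theorem 1 from Theorem 2

*Site percolation.* Let $T_\xi=T$ be the adjacency matrix of $\mathbb Z^d$, and let $V\in\{0,\infty\}$. This treats the upper edge. Conjugation by $(-1)^{x_1+\dots+x_d}$ treats the lower edge.

*Bond percolation.* The stars around the even sites partition the edges, so their configurations are independent. Generate the star at an even site $x$ as follows. With probability $(1-p)^{2d}$, close all its edges and set $V_x=\infty$. Otherwise set $V_x=0$ and use an independent configuration $\xi_x$ conditioned to contain an open edge.

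On the even sublattice put
$$T_\xi(x,y)=\sum_{o\sim x,\ o\sim y}\xi_x(xo)\,\xi_y(yo),$$
and let $T$ be this matrix with all edges open. Then $\|T\|=4d^2$. On the even sites, $A_\omega^2$ is the restriction of $T_\xi$ to $\{V=0\}$, extended by zero. By Theorem 2 it is localized in $(4d^2-\eta,\infty)$ for some $\eta\in(0,1)$.

Let $|f|\le1$ be supported in $\{E^2>4d^2-\eta\}$. Between even sites, only the even part of $f$ contributes to $f(A_\omega)$, and this part is a function of $A_\omega^2$. An odd endpoint can be moved to its $2d$ even neighbours using $f(A_\omega)=A_\omega f_1(A_\omega)=f_1(A_\omega)A_\omega$, where $f_1(E)=f(E)/E$. This proves (1).

*The Laplacian.* Orient each edge from its even to its odd endpoint. The Laplacian is $L_\omega=\nabla^*P\nabla$, where $P$ projects onto the open edges. The matrix $T=\nabla\nabla^*$ is $2$ plus the adjacency matrix of the line graph, and has norm $4d$. Theorem 2 applies to $PTP$. For $f$ supported near $4d$ we have $f(L_\omega)=\nabla^*Pf_1(PTP)P\nabla$, which gives (1). ∎

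The rest of the paper proves Theorem 3.

## 3. Removing defects

### Notation

The letter $C$ denotes constants depending only on $d$. Set
$$n_0=\Theta^\beta,\qquad n_{k+1}=n_k^{3/2},\qquad \ell_k=n_k^8,\qquad r_k=n_k^{11},$$
so that $\ell_{k+1}=n_kr_k$. The exponent $\beta=\beta(d)$ is chosen large after the constants $C$. Thus $n_0$ is large and dominates every power $\Theta^C$ that occurs. The decay rates are
$$m_0=\frac1{8\Theta^2},\qquad m_{k+1}=m_k\Big(1-\frac{10}{n_k}\Big).$$
They are all at least $m:=1/(16\Theta^2)$, and we put $m_\infty=m$.

We write $M_{YZ}$ for a block of a matrix $M$, and $M_Y=M_{YY}$. Define
$$\|M\|_\mu=\sup\{\|e^\chi Me^{-\chi}\|:\ |\chi(x)-\chi(y)|\le\mu|x-y|\}.$$
This norm is submultiplicative, is nondecreasing in $\mu$, and does not increase on passing to blocks. It satisfies $\|M_{YZ}\|\le e^{-\mu\operatorname{dist}(Y,Z)}\|M\|_\mu$. If $M$ is supported on $Y\times Y$, then $\|M\|_\mu\le e^{\mu\operatorname{diam}Y}\|M\|$.

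If $M$ is indexed by $Y\sqcup Z$, its Schur complement onto $Y$ is
$$\mathfrak S_Y(M)=M_Y-M_{YZ}M_Z^{-1}M_{ZY}.$$
We say that it *exists* when $M_Z$ is invertible. For $Y=\varnothing$ this means that $M$ is invertible. We use the standard fact that Schur complements can be taken in stages.

For $t\in I$ put
$$K=K(t)=H-t,\qquad \widehat K=K+\Theta1_D\ge1/\Theta.$$
For a set of cells $Q$, let $\partial Q$ be the set of wall sites at distance exactly one from $Q$. For a set of cells $B\subset Q$, define the **boundary response**
$$W(Q,B)=h_{\partial Q,Q}\big[(K+\Theta1_B)_Q^{-1}-K_Q^{-1}\big]h_{Q,\partial Q}$$
whenever both inverses exist. Its rank is at most the number of sites in $B$. It does not depend on wall potentials outside $Q$. By definition,
$$\mathfrak S_{X\setminus Q}(K)=\mathfrak S_{X\setminus Q}(K+\Theta1_B)+W(Q,B).\tag{3}$$

### The construction

Fix $t\in I$. Start with $D_0=D$ and $U_0=\varnothing$, and suppose $D_k$ and $U_k$ are defined.

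A **$k$-cluster** is a nonempty set $B\subset D_k$ of at most $n_k$ cells such that
$$\operatorname{diam}B\le\ell_k,\qquad \operatorname{dist}(B,D_k\setminus B)>20r_k.$$
Let $z_B$ be its lexicographically first cell. Let $Q_B(\rho)$ be the union of $\Lambda_\rho(z_B)$ and all connected components of $U_k$ within distance one of that ball.

The set $Q=Q_B(r_k)$ is an **island of level $k$**. It is **successful** if $W(Q,B)$ is defined and
$$\|W(Q,B)\|_{\rm HS}\le\ell_k^{-1}e^{-2m_{k+1}(r_k+\ell_k)}.\tag{4}$$
Obtain $U_{k+1}$ by adding all level-$k$ islands to $U_k$. Obtain $D_{k+1}$ by removing from $D_k$ the clusters of the successful ones. Put $D_\infty=\bigcap_kD_k$.

The following facts are immediate by induction on $k$.

- **(G1)** The components of $U_k$ are islands and have diameter at most $\ell_k/2$. The set $Q_B(\rho)$ and its adjacent cells lie in $\Lambda_{\rho+\ell_k}(z_B)$. Level-$k$ islands have diameter at most $3r_k$ and mutual distance greater than $17r_k$.
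- **(G2)** An island of level less than $k$ is contained in $Q_B(\rho)$ or is at distance at least two from it. In particular, any two islands are nested or at distance at least two.
- **(G3)** A successful island of level $k$ does not meet $D_{k+1}$. The set $D\setminus D_k$ is the disjoint union of the clusters of the successful islands of level less than $k$.

**Lemma 4 (replacement).** *Let $\mathcal J$ be a family of successful islands, with union $U$. Let $M$ be a symmetric matrix on a set of sites $Z\supset U$, agreeing with $K_Z$ in the rows and columns of $U$. Put*
$$M'=M+\sum_{(Q,B)\in\mathcal J}\big(\Theta1_B+W(Q,B)\big)_Z.$$
*For $Y\subset Z\setminus U$, the matrix $\mathfrak S_Y(M)$ exists if and only if $\mathfrak S_Y(M')$ does, and then they are equal.*

*Proof.* Add the terms one at a time, in order of decreasing level. By (G1)–(G3), the terms already added vanish in the rows and columns of the current island $Q$. As in (3), adding the term for $Q$ therefore leaves $\mathfrak S_{Z\setminus Q}$ unchanged. Now take the further Schur complement onto $Y$. ∎

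**Lemma 5 (decay).** *Let $W$ be the sum of the responses of any family of successful islands of level less than $k$, where $k\le\infty$. For $Y\subset Z\subset X$, the matrix $N=\mathfrak S_Y((\widehat K+W)_Z)$ exists, and*
$$N\ge\frac1{2\Theta},\quad \|N^{-1}\|_{m_k}\le2\Theta,\quad \|N-V_Y\|_{m_k}\le9\Theta^3,\quad \|N-\mathfrak S_Y(\widehat K_Z)\|\le\frac1{8\Theta}.$$

*Proof.* Responses of level $j$ have disjoint supports, each of diameter at most $2(r_j+\ell_j)$. So (4) gives $\|W\|_{m_k}\le\sum_j\ell_j^{-1}\le2/\ell_0$. For $m_k$-Lipschitz $\chi$, (A1) gives
$$\|e^\chi(\widehat K+W)e^{-\chi}-\widehat K\|\le\Theta(e^{m_0}-1)+2/\ell_0\le1/(2\Theta).$$
Thus every principal submatrix of $\widehat K+W$ is at least $1/(2\Theta)$, and its inverse has $\|\cdot\|_{m_k}$-norm at most $2\Theta$. Since $N^{-1}$ is a block of such an inverse, the first two bounds follow.

Next, $\|h+W\|_{m_k}\le2\Theta$. The formula for the Schur complement gives $\|N-V_Y\|_{m_k}\le3\Theta+1+8\Theta^3\le9\Theta^3$. The same formula and the resolvent identity bound the last difference by $\Theta^C/\ell_0\le1/(8\Theta)$. ∎

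### Dependence on the energy

The **$k$-state** of a cell $z$ records whether $z\in D$, and lists the islands of level less than $k$ containing $z$, with their clusters and outcomes. It determines whether $z\in D_k$, and also the component of $U_k$ containing $z$.

**Lemma 6.** *The $k$-state of $z$, as a function of $t$, depends only on the random variables in $\Lambda_{\ell_k/4}(z)$. Removing finitely many points splits $I$ into at most $\ell_k^{6d}$ open intervals, on each of which this state is constant.*

*Proof.* This is clear for $k=0$. The level-$k$ island $Q$ containing $z$, if there is one, and its cluster $B$ are determined by the $k$-states in $\Lambda_{25r_k}(z)$. Its outcome depends on the variables in $Q$ and the adjacent cells. Locality follows because $25r_k+\ell_k/4\le\ell_{k+1}/4$.

These $k$-states are simultaneously constant on each of at most $(51r_k)^d\ell_k^{6d}$ intervals. On each such interval $Q$ and $B$ are fixed. Let $|Q|\le\Theta(4r_k)^d$ be the number of sites of $Q$. The outcome can change only at a zero of $\det K_Q$, of $\det(K+\Theta1_B)_Q$, or of the polynomial obtained by squaring (4) and clearing denominators. That polynomial has degree at most $4|Q|$, and it is nonzero because $W(Q,B)\to0$ as $t\to\infty$.

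Each interval thus splits into at most $6|Q|+1$ pieces. The total is at most $\ell_{k+1}^{2d}\ell_k^{6d}=\ell_{k+1}^{6d}$. ∎

**Lemma 7.** *For any $t,t'\in I$, the components of $U_k(t)\cup U_k(t')$ have diameter at most $\ell_k/2$.*

*Proof.* Assume this for $k$. Suppose a path in $U_{k+1}(t)\cup U_{k+1}(t')$ reaches distance $8r_k$ from its start, and stop it when it first does so. By (G1), it meets at most one level-$k$ island for each energy. The distances from the start to the cells of these islands lie in two intervals of length $3r_k$.

The rest of $[0,8r_k]$ contains an interval of length $2r_k/3$. The path crosses this range of distances inside $U_k(t)\cup U_k(t')$, contradicting the hypothesis. So the new components have diameter less than $8r_k\le\ell_{k+1}/2$. ∎

## 4. Reducing the boundary response

Given $0<\tau\le1/(8\Theta)$, let $\nu(W)$ be the number of eigenvalues of a symmetric matrix $W$ with modulus greater than $\tau$, counted with multiplicity.

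**Lemma 8.** *Let $N$ and $W$ be real symmetric, and let $g=N^{-1}$ satisfy $\|g\|\le2\Theta$. Then $N+W$ has at most $\nu(W)$ eigenvalues in $(-\tau,\tau)$. If it has exactly $\nu(W)$, then every unit vector $a$ with $Wa=\lambda a$ and $|\lambda|>\tau$ satisfies*
$$|\langle a,ga\rangle+1/\lambda|\le48\Theta^2\tau.$$

*Proof.* Let $\mathcal V$ be the spectral subspace of $N+W$ for $(-\tau,\tau)$. Let $\Pi$ be the spectral projection of $W$ for $\{|\lambda|>\tau\}$. For $w\in N\mathcal V$,
$$\|w+Wgw\|\le\tau\|gw\|\le2\Theta\tau\|w\|.$$
Since $\|(1-\Pi)W\|\le\tau$, we get $\|(1-\Pi)w\|\le4\Theta\tau\|w\|\le\|w\|/2$. So $\Pi$ is injective on $N\mathcal V$, which proves the first claim.

In the case of equality, choose $w\in N\mathcal V$ with $\Pi w=a$. Then
$$\|w\|\le2,\qquad\|w-a\|\le8\Theta\tau,\qquad|1+\lambda\langle a,gw\rangle|\le4\Theta\tau\le\tfrac12.$$
As $|\langle a,gw\rangle|\le4\Theta$, the last inequality forces $1/|\lambda|\le8\Theta$. Divide it by $|\lambda|$ and replace $w$ by $a$. The resulting bound is $32\Theta^2\tau+16\Theta^2\tau$. ∎

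The next lemma is the influential-site argument.

**Lemma 9.** *Let $S$ be a set of wall sites, and let $M$ be a deterministic real symmetric matrix on $S$ with $\|M\|_m\le9\Theta^3$. Suppose $g=(M+V_S)^{-1}$ satisfies $\|g\|_m\le2\Theta$ almost surely. Then, for every real unit vector $a$ and every $v\in\mathbb R$,*
$$\mathbb P\big(|\langle a,ga\rangle-v|>\Theta^{-C}/|S|\big)\ge\Theta^{-C}.$$

*Proof.* Choose $x$ maximizing $|a(x)|$, so that $a(x)^2\ge1/|S|$. Put $w=ga$. Since $\sup_{x'}\sum_ye^{-m|x'-y|/2}\le\Theta^C$, we have $\|w\|_\infty\le\Theta^C|a(x)|$. Hence there is a deterministic $\rho\le\Theta^C$ such that
$$\sum_{|y-x|>\rho}|M(x,y)w(y)|\le|a(x)|/2.$$
Let $S'=S\cap\Lambda_\rho(x)$. On the event $|V_x|\le\Theta$, the identity $a(x)=V_xw(x)+\sum_yM(x,y)w(y)$ gives a site $y\in S'$ with $|w(y)|\ge\Theta^{-C}|a(x)|$.

Let $f=\langle a,ga\rangle$. For each $y\in S'$, let $f^y$ be its value after resampling $V_y$ independently. If $V_y$ changes by $\Delta$, the rank-one formula gives
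$$f-f^y=\frac{\Delta\,w(y)^2}{1+\Delta\,g(y,y)}.$$
When $|\Delta|\ge1/\Theta$, this has modulus at least $w(y)^2/(3\Theta)$. By (A2), for a suitable $\delta=\Theta^{-C}/|S|$,
$$\sum_{y\in S'}\mathbb P(|f-f^y|>2\delta)\ge\Theta^{-2}.$$
Each $f^y$ has the law of $f$, so each term is at most $2\mathbb P(|f-v|>\delta)$. Finally, $|S'|\le\Theta^C$. ∎

**Proposition 10.** *Fix $t\in I$. Condition on the history before level $k$, namely $D$ and all lower-level islands and outcomes. The island of a given $k$-cluster $B$ fails with conditional probability at most $e^{-n_k}$.*

*Proof.* The islands of each level are determined by the earlier history, and their outcomes use only $\xi$ and the potentials inside them. So the event that the history takes a given value depends only on $\xi$ and on the potentials in the corresponding set $U_k$. Condition on these variables. The wall potentials outside $U_k$ retain their product law.

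Write $n,\ell,r$ for $n_k,\ell_k,r_k$. Set $\tau=e^{-n}$ and $j_*=\lfloor n^2\rfloor$. Define
$$Q_j=Q_B(3(j+1)\ell)\quad(0\le j\le j_*),\qquad Q_{j_*+1}=Q_B(r),$$
and put $S_j=\partial Q_j$ and $W_j=W(Q_j,B)$. By (A5), all inverses below exist almost surely. The sets $S_j$ avoid $U_k$, have at most $n^C$ sites, and satisfy $\operatorname{dist}(S_j,S_{j+1})\ge\ell$.

Fix $j\le j_*$ and let $Z=Q_{j+1}\cup S_{j+1}$. Write
$$\mathfrak S_{S_j\cup S_{j+1}}\big((K+\Theta1_B)_Z\big)=\begin{pmatrix}N_{11}&N_{12}\\N_{21}&N_{22}\end{pmatrix}.$$
By the isolation of $B$ and (G2)–(G3), every defect meeting $Z$ belongs either to $B$ or to the cluster of a successful lower-level island inside $Q_{j+1}$. Apply Lemma 4 to these islands, and then Lemma 5. With $g=N_{11}^{-1}$, we obtain
$$\|g\|_m\le2\Theta,\qquad\|N_{11}-V_{S_j}\|_m\le9\Theta^3,\qquad\|N_{12}\|\le9\Theta^3e^{-m_k\operatorname{dist}(S_j,S_{j+1})}\le\tau/2.\tag{5}$$

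By (3), replacing $K+\Theta1_B$ with $K$ adds $W_j$ to $N_{11}$ and changes no other block. Eliminating $S_j$ in both matrices gives the recursion
$$W_{j+1}=N_{21}\big[N_{11}^{-1}-(N_{11}+W_j)^{-1}\big]N_{12}.\tag{6}$$

Suppose $N_{11}+W_j$ has $e$ eigenvalues in $(-\tau,\tau)$. By (5) and (6), $W_{j+1}$ is the sum of a symmetric matrix of rank at most $e$ and one of norm at most $(\tau/2)^2(2\Theta+1/\tau)\le\tau$. With Lemma 8, this gives
$$\nu(W_{j+1})\le e\le\nu(W_j).$$

Now condition on all variables except $V_{S_j}$. This fixes $W_j$ and $N_{11}-V_{S_j}$. If $\nu(W_j)>0$, fix a normalized eigenpair $(\lambda,a)$ of $W_j$ with $|\lambda|>\tau$. By Lemma 8, the equality $\nu(W_{j+1})=\nu(W_j)$ requires
$$|\langle a,ga\rangle+1/\lambda|\le48\Theta^2e^{-n}.$$
This window is narrower than the one in Lemma 9. So $\nu$ decreases strictly with conditional probability at least $q=\Theta^{-C}$.

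It follows that the expectation of $2^{\nu(W_j)}1_{\{\nu(W_j)>0\}}$ is multiplied by at most $1-q/2$ at each step. Since $\nu(W_0)\le\Theta n$,
$$\mathbb P\big(\nu(W_{j_*})>0\big)\le2^{\Theta n}(1-q/2)^{j_*}\le e^{-n}.$$

If $\nu(W_{j_*})=0$, then $\|W_{j_*}\|\le\tau$, so $\|(N_{11}+W_{j_*})^{-1}\|\le4\Theta$ in the last step. Also $\operatorname{dist}(S_{j_*},S_{j_*+1})\ge r-4n^{10}$. Thus (5) and (6) give
$$\|W_{j_*+1}\|_{\rm HS}\le n^Ce^{-2m_k(r-4n^{10})}.$$
This implies (4), because $m_{k+1}(r+\ell)\le m_k(r-9n^{10})$. ∎

**Proposition 11.** *For a suitable $\gamma(d)$, the numbers $\pi_k=\sup_{t\in I,\,z}\mathbb P(z\in D_k(t))$ satisfy $\pi_k\le\ell_k^{-k}$.*

*Proof.* Fix an integer $i$ with $8d(2/3)^i\le1/4$. Let $\alpha=2d(3/2)^i+3d+6$ and $\gamma=8\beta\alpha$. We prove $\pi_k\le\ell_k^{-\alpha-k}$ by induction. For $k=0$ this is (A4).

If $z\in D_{k+1}$, then $z\in D_k$ and one of three cases occurs.

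1. Another cell of $D_k$ is at distance in $(\ell_k/2,21r_k]$ from $z$. By Lemma 6, this has probability at most $\ell_{k+1}^d\pi_k^2$.

2. The set $D_k\cap\Lambda_{\ell_k/2}(z)$ has more than $n_k$ cells. Put $k'=\max(k-i,0)$. We can select $\lceil\sqrt{n_k}\rceil$ of these cells whose events of membership in $D_{k'}$ are independent. For $k'=0$, any selection works. Otherwise, select greedily at mutual distance greater than $\ell_{k'}/2$; each choice excludes at most $(\ell_{k'}+1)^d\le\sqrt{n_k}$ cells. Since $D_k\subset D_{k'}$ and $\pi_{k'}\le\ell_k^{-2d}$, a union bound gives probability at most
$$\big((\ell_k+1)^d\pi_{k'}\big)^{\lceil\sqrt{n_k}\rceil}\le e^{-\sqrt{n_k}}.$$

3. The set $D_k\cap\Lambda_{\ell_k/2}(z)$ is a $k$-cluster whose island fails. By Proposition 10, this has probability at most $e^{-n_k}$.

Therefore
$$\pi_{k+1}\le\ell_{k+1}^{\,d-4(\alpha+k)/3}+2e^{-\sqrt{n_k}}\le\ell_{k+1}^{-\alpha-k-1}.$$
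The last step uses $\alpha\ge3d+6$, $k\le C\log n_k$, and the size of $n_0$. ∎

## 5. From fixed energies to eigenfunctions

A successful island may be extremely close to resonance, so an eigenfunction can be far larger inside it than on its boundary. We measure this amplification using
$$\kappa_E(J)=\frac{|J|}{\sup_{t\in J}(t-E)^2},$$
where $J$ is an interval and $|J|$ is its length.

**Lemma 12 (test intervals).** *Let $\varphi(t)=\sum_{i=1}^nc_i/(e_i-t)$ with $c_i\ge0$ and $e_i\in\mathbb R$, and let $M>0$. There is a family of at most $2n+1$ open subintervals $J$ of $I$ such that, for every $E\in I\setminus\{e_1,\dots,e_n\}$ with $|\varphi(E)|<M$,*
$$\varphi'(E)\le16nM\max_J\kappa_E(J).$$

*Proof.* Take the components of $\{t\in I\setminus\{e_1,\dots,e_n\}:|\varphi(t)|<M\}$. There are at most $n+1$, since $\varphi$ is monotone between the $e_i$. For each $i$ with $0<c_i\le4M|I|$, add an interval $J_i\subset I$ of length $c_i/(4M)$ whose closure contains the point of $\overline I$ nearest to $e_i$.

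Let $J_0$ be the component containing $E$, and put $\delta_i=|e_i-E|$. For $t_1<t_2$ in $J_0$,
$$\sum_i\frac{c_i(t_2-t_1)}{(e_i-t_1)(e_i-t_2)}=\varphi(t_2)-\varphi(t_1)\le2M,$$
and every term is nonnegative. Letting $t_1,t_2$ tend to the endpoints of $J_0$ gives
$$c_i|J_0|\le2M\delta_i(\delta_i+|J_0|).$$

Consider an index with $c_i>0$. If $\delta_i\ge|J_0|$, then $c_i/\delta_i^2\le4M/|J_0|\le4M\kappa_E(J_0)$. Otherwise $c_i\le4M\delta_i\le4M|I|$. Then $J_i$ is defined and lies within $2\delta_i$ of $E$, so $c_i/\delta_i^2\le16M\kappa_E(J_i)$. Sum over $i$. ∎

### The good events

Fix a site $x$. Consider every set $Q'$ that, for some energy in $I$, is an island of level less than $k$ containing $x$. For each, apply Lemma 12 with $M=\ell_k^{d+1}$ to
$$\varphi_{Q'}(t)=\operatorname{tr}\big[h_{\partial Q',Q'}(H_{Q'}-t)^{-1}h_{Q',\partial Q'}\big].$$
Let $\mathcal T_k$ consist of all the resulting intervals, together with $I$. By Lemma 6, $|\mathcal T_k|\le\ell_k^C$, and $\mathcal T_k$ depends only on the variables in $\Lambda_{\ell_k/4}(x)$.

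Let $\Omega_k(x)$ be the event that both of the following hold.

- **(a)** For every $t\in I$, the set $D_k(t)\cap\Lambda_{\ell_{k+3}}(x)$ has diameter at most $\ell_k$.
- **(b)** For every $J\in\mathcal T_k$, the set of $t\in J$ with $D_k(t)\cap\Lambda_{\ell_{k+3}}(x)\subset\Lambda_{\ell_k}(x)$ has measure at least $|J|/2$.

**Lemma 13.** $\mathbb P(\Omega_k(x)^c)\le\ell_k^{C-k}$.

*Proof.* Let $|z-z'|>\ell_k$. By Lemma 6, the sets $\{t:z\in D_k(t)\}$ and $\{t:z'\in D_k(t)\}$ are independent, and each has at most $\ell_k^C$ connected components. Mark the endpoints and midpoints of these components. If the two sets meet, one of them contains a marked point of the other. Conditioning on each set in turn bounds the probability of this by $\ell_k^C\pi_k$. Summing over $z,z'\in\Lambda_{\ell_{k+3}}(x)$ treats (a).

For (b), condition on the variables in $\Lambda_{\ell_k/4}(x)$. They determine $\mathcal T_k$ and are independent of the $k$-states outside $\Lambda_{\ell_k}(x)$. By Fubini, the exceptional subset of $J$ has expected measure at most $\ell_k^C\pi_k|J|$. Apply Markov's inequality, sum over $J$, and use Proposition 11. ∎

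### The eigenfunction bound

Let $Hu=Eu$ with $E\in I$ and $u\ne0$ real. Then $D_\infty(E)\ne\varnothing$. Otherwise Lemmas 4 and 5, applied to all successful islands, would make $K(E)$ invertible. Choose any $z\in D_\infty(E)$ and call it the *center* of $u$.

**Proposition 14.** *Let $R=|x-z|$ satisfy $\ell_{k+1}\le R<\ell_{k+2}$. On the event $\bigcap_{j\ge k}\Omega_j(x)$,*
$$|u(x)|^2\le R^Ce^{-mR}\,\|u_{\Lambda_{2R}(x)}\|^2.$$

*Proof.* **Step 1: the geometry at energy $E$.** Let $B$ be the cluster of a successful island of level $j\ge k$. Since $z\in D_{j+1}$, we have $z\in D_j\setminus B$, so $\operatorname{dist}(z,B)>20r_j$. By (a), $B$ misses $\Lambda_{\ell_{j+3}}(x)$. Thus every successful island meeting $\Lambda_{3R}(x)$ has level less than $k$.

Let $z'\in D_\infty(E)$, and take the least $j\ge k$ with $z'\in\Lambda_{\ell_{j+3}}(x)$. By (a), $|z'-z|\le\ell_j$. If $j>k$, then $|z'-x|\le\ell_{k+2}+\ell_j\le\ell_{j+2}$, contradicting minimality. Hence
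$$D_\infty(E)\subset\Lambda_{\ell_k}(z).\tag{7}$$

**Step 2: amplification at $x$.** We claim that there are $J\in\mathcal T_k$ and a set of sites $Y\subset\Lambda_{\ell_k}(x)$, avoiding all successful islands at energy $E$, such that
$$|u(x)|^2\le\ell_k^C\,\kappa_E(J)\,\|u_Y\|^2.\tag{8}$$

If $x$ lies in no successful island, take $Y=\{x\}$ and $J=I$, noting that $\kappa_E(I)\ge1$.

Otherwise let $Q'$ be the largest successful island containing $x$, and let $Y=\partial Q'$. By Step 1, $Q'$ has level less than $k$. By (G2) and maximality, $Y$ avoids all successful islands. Every defect meeting $Q'\cup Y$ belongs to the cluster of a successful island contained in $Q'$, possibly $Q'$ itself. Lemmas 4 and 5 therefore give
$$\|h_{YQ'}(H_{Q'}-E)^{-1}h_{Q'Y}\|\le10\Theta^3.$$
So $|\varphi_{Q'}(E)|\le10\Theta^4\ell_k^d<\ell_k^{d+1}$. Now $u_{Q'}=-(H_{Q'}-E)^{-1}h_{Q'Y}u_Y$, and the squared Hilbert–Schmidt norm of the matrix in this formula is $\varphi_{Q'}'(E)$. Lemma 12 proves (8).

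**Step 3: a surface adapted to two energies.** By (b) and Lemma 6, there is an open interval $J'\subset J$ with
$$|J'|\ge\ell_k^{-C}|J|$$
on which all $k$-states in $\Lambda_{R/2}(z)$ are constant and $D_k(t)\cap\Lambda_{R/2}(z)=\varnothing$.

Fix $t_0\in J'$. Let $Q$ be the union of $\Lambda_{R/4}(z)$ and the components of $U_k(E)\cup U_k(t_0)$ within distance one of it. Put $S=\partial Q$. By Lemma 7, $Q\cup S\subset\Lambda_{R/3}(z)$, so $\operatorname{dist}(S,Y)\ge R/2$.

By construction and Step 1, each successful island at energy $E$ is inside $Q$ or at distance at least two from it. The same holds for each island of level less than $k$ at any energy $t\in J'$. Set
$$\sigma=\|u_S\|,\qquad f=h_{QS}u_S=-(H_Q-E)u_Q,\qquad F_0=\langle f,\widehat K(E)_Q^{-1}f\rangle.$$

**Step 4: the exterior, at energy $E$.** Let $Z=X\setminus Q$. Let $W$ be the sum of the responses of the successful islands outside $Q$ at energy $E$. By (7), their clusters cover $D\setminus Q$. By Lemma 4, the matrices $K(E)_Z$ and $(\widehat K(E)+W)_Z$ have the same Schur complements onto $S$ and onto $S\cup Y$.

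The vector $K(E)_Zu_Z=-h_{ZQ}u_Q$ is supported on $S$. Hence the Schur complement $N$ onto $S\cup Y$ satisfies $N_{YY}u_Y+N_{YS}u_S=0$. Lemma 5 gives
$$\|u_Y\|\le18\Theta^4e^{-mR/2}\sigma.\tag{9}$$
If $\sigma=0$, then (8) and (9) finish the proof. Assume $\sigma>0$.

Similarly, the Schur complement $N'$ onto $S$ satisfies $N'u_S=-h_{SQ}u_Q$. The matrix $W$ vanishes in the rows of $Q$, and $h$ does not couple $Q$ to $Z\setminus S$. Therefore
$$N'-h_{SQ}\widehat K(E)_Q^{-1}h_{QS}=\mathfrak S_S(\widehat K(E)+W)\ge\frac1{2\Theta}.$$
Evaluating this form on $u_S$ gives
$$-\langle f,u_Q\rangle\ge F_0+\frac{\sigma^2}{2\Theta}.\tag{10}$$

**Step 5: the interior, at energies in $J'$.** For $t\in J'$, every defect meeting $Q\cup S$ belongs to the cluster of a successful island of level less than $k$ inside $Q$. By Lemmas 4 and 5, $H_Q-t$ is invertible, and
$$F(t):=\langle f,(H_Q-t)^{-1}f\rangle$$
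is within $\sigma^2/(8\Theta)$ of $\langle f,\widehat K(t)_Q^{-1}f\rangle$. By the resolvent identity, the latter is within $|t-E|\Theta^4\sigma^2\le\sigma^2/(8\Theta)$ of $F_0$. Thus
$$|F(t)-F_0|\le\frac{\sigma^2}{4\Theta}\qquad(t\in J').\tag{11}$$

By the mean value theorem, there is $t\in J'$ for which $v=(H_Q-t)^{-1}f$ satisfies
$$\|v\|^2=F'(t)\le\frac{\sigma^2}{\Theta|J'|}.$$
Since $f=-(H_Q-E)u_Q$,
$$F(t)=\langle v,f\rangle=-\langle f,u_Q\rangle-(t-E)\langle v,u_Q\rangle.$$
Together with (10) and (11), this gives $\sigma^2/(4\Theta)\le|t-E|\,\|v\|\,\|u_Q\|$. Squaring and using the bound on $\|v\|$, we obtain
$$\sigma^2\le\frac{16\Theta(t-E)^2}{|J'|}\|u_Q\|^2\le\frac{\ell_k^C}{\kappa_E(J)}\|u_Q\|^2.\tag{12}$$

Combine (8), (9) and (12). The factor $\kappa_E(J)$ cancels, and $Q\subset\Lambda_{2R}(x)$. ∎

### Proof of Theorem 3

It suffices to treat large $L=|x-y|$. Choose $k$ with $\ell_{k+1}\le L/2<\ell_{k+2}$. By Lemma 13, the event $\bigcap_{j\ge k}(\Omega_j(x)\cap\Omega_j(y))$ fails with probability at most
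$$2\sum_{j\ge k}\ell_j^{C-j}\le C_sL^{-s}\qquad\text{for every }s.$$

Work on this event, and take a real orthonormal eigenbasis of $H$. Each basis vector $u$ with eigenvalue in $I$ has its center at some distance $R\ge L/2$ from a point $x'\in\{x,y\}$. Both $x$ and $y$ lie in $\Lambda_{2R}(x')$, so Proposition 14 gives
$$|u(x)u(y)|\le R^Ce^{-mR/2}\|u_{\Lambda_{2R}(x')}\|^2.$$
For fixed $R$ and $x'$, the sum of $\|u_{\Lambda_{2R}(x')}\|^2$ over the whole basis is at most $\Theta(4R+1)^d$. Hence, for $L$ large depending only on $d$ and $\Theta$,
$$\mathcal C_H(x,y;I)\le\sum_{R\ge L/2}R^Ce^{-mR/2}\le e^{-mL/5}.$$
This proves Theorem 3, and with it Theorems 1 and 2. ∎
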